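\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cost}{\operatorname{\mathbf{MST}}}
\newcommand{\ecost}{\widehat{\operatorname{\mathbf{MST}}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\title{Streaming Euclidean MST by Counting Sparse Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We revisit the problem of estimating the cost of the Euclidean Minimum Spanning Tree (MST) of $n$ high-dimensional points, given in one pass as a stream of insertions and deletions. An $O(\eps^{-2}\log\eps^{-1})$ approximation in $n^{O(\eps)}$ space is due to [Chen, Cohen-Addad, Jayaram, Levi, Waingarten, STOC '23]. We give a short proof of their theorem, with the approximation improved to $O(\eps^{-1})$. Our estimator counts the components of the threshold graphs that have few points around them, and ignores all others. A potential argument shows that this loses only a constant factor, and the count is sketched by subsampling balls. The only external result we use is the Johnson--Lindenstrauss lemma.

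Changing one radius in the sketch gives an $O(c)$ approximation in $n^{O(1/c^2)}$ space, up to polylogarithmic factors. In particular, polylogarithmic space suffices for an $O(\sqrt{\log n/\log\log n})$ approximation.
\end{abstract}

\section{Introduction}

Algorithms for the minimum spanning tree (MST) go back to Bor\r{u}vka~\cite{Bor26}. In sublinear models of computation the tree is too large to write down, and one asks for its cost. Chazelle, Rubinfeld, and Trevisan~\cite{CRT05} showed how to estimate this cost by counting connected components, and Czumaj and Sohler~\cite{CS09} carried their method over to metric spaces.

We work in the geometric streaming model of Indyk~\cite{Ind04}. Points of $[\Lambda]^d$ are inserted and deleted, and at the end of the stream we must approximate
\[ \cost(P)=\min_{T\text{ spanning }P}\ \sum_{(p,q)\in T}\|p-q\|_2, \]
where $P$ is the set of $n$ points that remain. Frahling, Indyk, and Sohler~\cite{FIS05} obtained a $(1+\eps)$ approximation with space exponential in $d$. In high dimensions, tree embeddings led to polylogarithmic approximations~\cite{Ind04,AIK08}, the best of which is the $\tilde O(\log n)$ of~\cite{CJLW22}. The first constant factor in sublinear space is the main theorem of Chen, Cohen-Addad, Jayaram, Levi, and Waingarten~\cite{CCJLW23}: a linear sketch of size $n^{O(\eps)}$ with approximation $O(\eps^{-2}\log\eps^{-1})$. This is still the tradeoff quoted in recent work~\cite{PSW26}, and we know of no other proof of it.

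That proof is long. It analyzes a two-pass estimator through a graph decomposition and a classification of points by local density. It then designs and analyzes a second estimator for one pass, which it implements with a new three-level $\ell_p$ sampler. This suggests the following question:
\begin{quote}
\begin{center}
{\it Is there an elementary reason why one pass suffices to approximate Euclidean MST to a constant factor?}
\end{center}
\end{quote}

\subsection{Our Results}

Our main result is an elementary proof of the one-pass theorem of~\cite{CCJLW23}, with a better approximation factor.

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1)$, and let $x\in\R^{\Lambda^d}$ be the indicator vector of an $n$-point set $P\subset[\Lambda]^d$ in the $\ell_2$ metric. There is a randomized linear function $F:\R^{\Lambda^d}\to\R^s$, with $s=n^{O(\eps)}\polylog(nd\Lambda)$, such that from $F(x)$ one can compute a value $\ecost(P)$ which, with probability $1-1/\poly(n)$, satisfies
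\[ \cost(P)\le\ecost(P)\le O(1/\eps)\cdot\cost(P). \]
The algorithm uses $O(s)$ bits in total, including its random bits.
\end{theorem}

We display the dependence on $d$ and $\Lambda$, which the statement in~\cite{CCJLW23} suppresses (their algorithm also pays for it, for example by guessing among $O(\log(d\Lambda))$ diameters). For fixed $\eps$ we have $s=n^{O(\eps)}$ whenever $\log(d\Lambda)\le n^{o(1)}$. Like theirs, our theorem bounds space and not running time, and we use exhaustive search freely.

A short addition to the proof improves the exponent.

\begin{theorem}\label{thm:sharp}
Theorem~\ref{thm:main} holds with $s=n^{O(\eps^2)}\polylog(nd\Lambda)$.
\end{theorem}

Thus the space for an $O(c)$ approximation drops from $n^{\tilde O(1/\sqrt c)}$ to $n^{O(1/c^2)}$. When $d\Lambda\le\poly(n)$, taking $\eps^2=\log\log n/\log n$ gives an $O(\sqrt{\log n/\log\log n})$ approximation in $\polylog(n)$ space, which improves on~\cite{CJLW22} for the $\ell_2$ metric.

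\paragraph{Conceptual Contribution and Main Insights.}
We keep the starting point of~\cite{CRT05,CS09,FIS05,CCJLW23}, which is to count the components of threshold graphs on a discretized point set. From~\cite{CCJLW23} we also take the idea of storing a ball when it holds few points, and the use of a volume ratio to pay for capturing that ball. Two observations shorten the rest.
\begin{enumerate}
\item A component that we cannot see in full may be ignored. The estimator then never overcounts, so its upper bound is immediate. Its lower bound is a single charging argument.
\item The sketch only has to certify that a ball holds \emph{few} points. It never has to certify that a larger ball around it holds many. This second test is the reason for the nested sampling in~\cite{CCJLW23}, and without it ordinary subsampling is enough.
\end{enumerate}

\paragraph{Other Related Work.}
The paper~\cite{CCJLW23} also contains a multi-pass $(1+\eps)$ approximation, and an $\Omega(\sqrt n)$ space lower bound for one-pass approximations better than $1.1$. We do not revisit those results. Sampling a region of space together with a linear summary of its contents is a technique of~\cite{FIS05}, used for high-dimensional facility location in~\cite{CFJKVY22}. In the massively parallel model, Oh and Shin~\cite{OS26} charge the distance from a point to its $k$-th nearest neighbor to a locally computed tree and an MST edge leaving it, which is close in spirit to one step of our lower bound. For Euclidean diameter in dynamic streams, an exponent of $1/c^2$ is known to be nearly optimal~\cite{PSW26}. We know of no such lower bound for MST.

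\subsection{Techniques}

\subsubsection{Ignoring Crowded Components}
Let $c_t$ be the number of components when points at distance at most $t$ are joined. Then $\sum_t t(c_t-1)$, summed over powers of two, is within a constant factor of the MST cost. We count a component only if the ball around it, of radius $O(1/\eps)$ times the sum of $t$ and its diameter, holds polylogarithmically many discretized points.

To see that this count is large enough, we grow clusters as in Kruskal's algorithm and track the sum of their diameters. The growth of a cluster that contains a counted component is paid for by the estimator. A cluster that contains none lies in a crowded ball. There are very few disjoint crowded balls, so we designate some as \emph{hubs} and connect every other such cluster to a hub, for $O(1/\eps)$ times its diameter. The cluster then disappears into the hub, so its diameter is charged only once. As in~\cite{CS09}, clusters of diameter more than a logarithmic multiple of $t$ are too few to matter. The hubs are chosen as in the Vitali covering lemma, and the potential resembles that of the ball-merging constructions of~\cite{San98,Jer99}.

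\subsubsection{Sketching with Overlapping Balls}
We reduce the dimension to $m=O(\log n)$ and place a ball around \emph{every} lattice point. By translation invariance, each input point lies in the same number of balls. It lies well inside an $e^{-O(\eps m)}=n^{-O(\eps)}$ fraction of them. We encode the contents of each ball in one integer, subsample the balls with a pairwise independent hash function, and count the components we see. This replaces the random ball partitions of~\cite{CCJLW23} and their derandomization.

\subsection{Roadmap}
Section~\ref{sec:prelims} reduces the dimension and discretizes the input. Section~\ref{sec:estimator} defines and analyzes the estimator. Section~\ref{sec:sketch} sketches it, which completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp} and is not needed for the main result.

\section{Preliminaries}\label{sec:prelims}

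\paragraph{Basic Notation.}
We write $\|\cdot\|$ for the $\ell_2$ norm, $\cB(p,r)$ for the closed ball of radius $r$ around $p$, and $\|u\|_0$ for the number of non-zero coordinates of $u$. Diameters are always Euclidean. For a graph $G$ and a vertex set $U$, the induced subgraph is $G(U)$. A bare $\polylog$ denotes a fixed polynomial in $\log(nd\Lambda)$.

We assume that $n\ge2$ is known in advance; an upper bound is enough. Replacing $1/\eps$ by $\lceil\min\{1/\eps,\log n\}\rceil$ does not weaken either theorem, so we assume that $1/\eps$ is an integer of size $O(\log n)$. Set $C=6/\eps$.

\paragraph{Streaming Model and Linear Sketching.}
An insertion or deletion changes one coordinate of $x$ by $\pm1$, so a linear function of $x$ can be maintained in one pass. All our sketches have integer coefficients. Each counter is stored modulo a number exceeding its largest possible final value, so the intermediate states of the stream play no role. Applying a fixed map to every point transforms $x$ linearly.

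\subsection{Dimension Reduction}

We use the Johnson--Lindenstrauss lemma with limited independence.

\begin{fact}[{\cite[Theorem 2.2]{CW09}}]\label{fact:jl}
There are integers $m,k\ge2$, both $\Theta(\log n)$, with the following property. If the entries of $\Pi\in\{-1,1\}^{m\times d}$ are uniform and $k$-wise independent, then each fixed $u\in\R^d$ satisfies $\frac m2\|u\|^2\le\|\Pi u\|^2\le2m\|u\|^2$ with probability at least $1-1/(10n^2)$.
\end{fact}

Such a matrix has a seed of $\polylog$ bits. Let $t_0=4m$, and map each point $p$ to $100Ct_0\cdot\Pi p$. With probability at least $9/10$, this multiplies all distances in $P$ by a known factor, up to a distortion of $2$. So from now on we assume that $P\subset\Z^m$, that all coordinates are at most $\poly(nd\Lambda)$ in absolute value, and that
\begin{equation}\label{eq:mindist}
\|p-q\|\ge100Ct_0\qquad\text{for all distinct }p,q\in P.
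\end{equation}
We write $W=\cost(P)$ for the cost of this new set.

\subsection{Randomly Shifted Grids}

The \emph{levels} are $\cL=\{t_0,2t_0,\dots,2^{L-1}t_0\}$, where $L=O(\log(nd\Lambda))$ is fixed so that the top level is at least $\diam(P)$. Sums over $t$ range over $\cL$. For a level $t$, let $\sigma=t/(4m)$, draw $\xi\in\{0,\dots,\sigma-1\}^m$ uniformly, and define
\[ f_t(p)=\sigma\lfloor(p+\xi)/\sigma\rfloor,\qquad V_t=f_t(P)\subset\Z^m, \]
with the floor taken in each coordinate. Then $\|f_t(p)-p\|\le\sigma\sqrt m\le t/4$. Let $G_t$ be the graph on $V_t$ that joins points at distance at most $t$. The next bound is the standard one for shifted grids~\cite{Ind04}.

\begin{lemma}\label{lem:grid}
Let $D=40m^2L$. With probability at least $9/10$, we have $\sum_t t(|V_t|-1)\le DW$.
\end{lemma}
\begin{proof}
Fix an MST of $P$. At least $|V_t|-1$ of its edges $(p,q)$ have $f_t(p)\ne f_t(q)$. For a given edge, this has probability at most $\|p-q\|_1/\sigma\le4m^2\|p-q\|/t$. The sum therefore has expectation at most $4m^2LW$, and Markov's inequality applies.
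\end{proof}

\section{An Estimator from Sparse Components}\label{sec:estimator}

\subsection{The Estimator}

Set $K=2000C^2LD$, which is $\polylog$.

\begin{definition}
A connected component $A$ of $G_t$ is \emph{sparse} if, for every $a\in A$,
\[ \big|V_t\cap\cB\big(a,\,C(\diam(A)+t)\big)\big|\le K. \]
Let $c_t$ be the number of components of $G_t$, and let $g_t\le c_t$ be the number of sparse ones.
\end{definition}

The following two lemmas show that any count between $g_t$ and $c_t$ gives an $O(C)$ approximation.

\begin{lemma}\label{lem:upper}
We have $\sum_t t(c_t-1)\le4W$.
\end{lemma}

\begin{lemma}\label{lem:lower}
If the conclusion of Lemma~\ref{lem:grid} holds, then $\sum_t t(g_t-1)\ge W/(48C)$.
\end{lemma}

\subsection{Upper Bounding the Estimator}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Fix an MST of $P$. The endpoints of an edge of length at most $t/2$ are mapped by $f_t$ to equal or adjacent vertices of $G_t$. Hence $c_t-1$ is at most the number of MST edges longer than $t/2$. An edge of length $\ell$ thus contributes at most $\sum_{t<2\ell}t\le4\ell$.
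\end{proof}

\subsection{Lower Bounding the Estimator}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
We build a spanning tree of $P$ in rounds, one for each level in increasing order. We maintain a partition of $P$ into \emph{clusters}, starting from singletons, and buy one edge whenever two clusters merge. At the start of round $t$, distinct clusters will be more than $2t$ apart. For $t=t_0$ this holds by (\ref{eq:mindist}). With $t$ the current level, define the \emph{width} of a cluster $S$ and the potential by
\[ w(S)=\diam(S)+2t,\qquad \Phi=\sum_S w(S)-2t\ \ge\ \sum_S\diam(S). \]

\smallskip\noindent\textbf{Three kinds of clusters.}
At the start of round $t$, the images $f_t(S)$ of distinct clusters are more than $t$ apart, so each is a union of components of $G_t$. Call $S$ \emph{long} if $\diam(S)>4Lt$, and let $\ell_t$ be the number of long clusters. Among the other clusters, at most $g_t$ have a sparse component in their image. Call the remaining ones \emph{crowded}.

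If $S$ is crowded, then $f_t(S)$ contains a component $A$ that is not sparse, and $\diam(A)+t\le w(S)$. So there is a ball $B_S$ of radius $Cw(S)\le6CLt$, centered in $f_t(S)$, that contains more than $K$ points of $V_t$. This ball also contains $S$.

\smallskip\noindent\textbf{Step 1: absorbing crowded clusters.}
Scan the crowded clusters in order of increasing width. Declare $S$ a \emph{hub} if $B_S$ is disjoint from the balls of all earlier hubs of this round. The number $h_t$ of hubs satisfies $h_t(K+1)\le|V_t|$, and so
\begin{equation}\label{eq:hubs}
h_t\le(|V_t|-1)/K.
\end{equation}
For every other crowded cluster $S$, the ball $B_S$ meets the ball of a hub whose radius is no larger. Merge $S$ into that hub, using an edge of length at most $4Cw(S)$, and say that $S$ is \emph{absorbed}.

After all these merges, each point of an enlarged hub is within $18CLt$ of the center of the hub's ball. So this step removes the widths of the absorbed clusters from $\Phi$, and adds at most $36CLt\,h_t$. The number of clusters left is
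\begin{equation}\label{eq:left}
k_t\le g_t+h_t+\ell_t.
\end{equation}

\smallskip\noindent\textbf{Step 2: moving to the next level.}
Pass from level $t$ to level $2t$, so that widths become $\diam(S)+4t$. This adds $2t(k_t-1)$ to $\Phi$. Then, while two clusters $S,S'$ are within distance $4t$, merge them by their shortest edge. This does not increase $\Phi$, because $\diam(S\cup S')\le\diam(S)+\diam(S')+4t$. These edges cost at most $4t(k_t-1)$ in total, and the clusters are now separated as the next round requires. After the last round, one cluster remains.

\smallskip\noindent\textbf{Accounting.}
The initial value of $\Phi$, together with everything ever added to it, is at most
\[ I=2t_0(n-1)+\sum_t\big(2t(k_t-1)+36CLt\,h_t\big). \]
Since $\Phi$ stays non-negative, the absorbed clusters of all rounds have total width at most $I$. So the edges of Step 1 cost at most $4CI$. Those of Step 2 cost at most $2I$, and therefore $W\le6CI$.

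At the start of round $t$ we have $4Lt\,\ell_t\le\Phi\le I$, so $\sum_t2t\,\ell_t\le I/2$. Substituting (\ref{eq:left}) into the definition of $I$ now gives
\[ \frac{W}{12C}\le\frac I2\le 2\sum_t t(g_t-1)+2t_0(n-1)+38CL\sum_t t\,h_t. \]
The second term on the right is at most $W/(50C)$ by (\ref{eq:mindist}). By (\ref{eq:hubs}) and Lemma~\ref{lem:grid}, the third is at most $38CLDW/K\le W/(50C)$. The lemma follows, since $\frac1{12}-\frac1{25}\ge\frac1{24}$.
\end{proof}

\section{A Single-Pass Sketch for the Estimator}\label{sec:sketch}

Set $\eta=1/(96CD)$. The sketch for each level is given by the following lemma.

\begin{lemma}\label{lem:sketch}
Fix a level $t$ and the map $f_t$. There is a linear sketch using $e^{O(\eps m)}\polylog$ bits which, with probability at least $1-1/(10L)$, returns a value $Y_t$ with
\[ g_t-\eta|V_t|/4\ \le\ Y_t\ \le\ c_t+\eta|V_t|/4. \]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main} Given Lemma~\ref{lem:sketch}}

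\begin{proof}[Proof of Theorem~\ref{thm:main}]
With probability at least $7/10$, the dimension reduction, Lemma~\ref{lem:grid}, and the sketches of all $L$ levels succeed. Assume that they do, and let $\hat c_t$ be the integer nearest to $Y_t$. Then
\[ g_t-\eta(|V_t|-1)\le\hat c_t\le c_t+\eta(|V_t|-1). \]
Indeed, if $|V_t|=1$ then $g_t=c_t=\hat c_t=1$. Otherwise, rounding at most doubles the distance to the interval $[g_t,c_t]$, whose endpoints are integers, and $|V_t|/2\le|V_t|-1$.

Let $\hat Z=\sum_t t(\hat c_t-1)$. By Lemmas~\ref{lem:grid}, \ref{lem:upper} and \ref{lem:lower},
\[ \frac{W}{96C}=\frac{W}{48C}-\eta DW\le\hat Z\le4W+\eta DW\le5W. \]
A known multiple of $\hat Z$ is therefore an $O(1/\eps)$ approximation from above to the original cost. Taking the median of $O(\log n)$ independent copies makes the failure probability $1/\poly(n)$. Since $m=O(\log n)$, the space is $n^{O(\eps)}\polylog$.
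\end{proof}

\subsection{Sketching Tools}

We need two standard tools, and prove both. The first is sparse recovery from moments, as in Prony's method. The second is subsampling at geometric rates, as in~\cite{GT01}. For integers $N,M\ge2$, let $\cX=\{u\in\Z_{\ge0}^N:\|u\|_1\le M\}$.

\begin{lemma}[Sparse recovery]\label{lem:recovery}
For each $k\ge1$ there is a linear form $\mu_k$, with positive integer coefficients, such that for $u\in\cX$ the value $\mu_k(u)$ determines whether $\|u\|_0\le k$, and if so determines $u$. Storing, updating and decoding this value takes $\poly(k,\log(NM))$ bits.
\end{lemma}
\begin{proof}
Let $b=MN^{2k}+1$ and $\mu_k(u)=\sum_{j=0}^{2k}b^j\sum_{i=1}^N i^ju_i$. Its digits in base $b$ are the moments $\sum_i i^ju_i$. Suppose that $u,u'\in\cX$ have $\mu_k(u)=\mu_k(u')$, and that the support $T$ of $u$ has size at most $k$. Then $\sum_iQ(i)u_i=\sum_iQ(i)u'_i$ for every polynomial $Q$ of degree at most $2k$. Taking $Q(i)=\prod_{a\in T}(i-a)^2$ shows that $u'$ is supported in $T$. Taking the Lagrange polynomials of $T$ then shows that $u'=u$. So the decoder can try all $k$-sparse vectors in $\cX$.
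\end{proof}

\begin{lemma}[Sums over the support]\label{lem:sums}
Let $\delta\in(0,1)$, and let $\psi$ be a $[0,1]$-valued function with $\psi(i,0)=0$ for all $i$. There is a linear sketch of $y\in\cX$ which, with probability at least $1-\delta$, estimates $\sum_i\psi(i,y_i)$ to additive error $\delta\|y\|_0$. It uses $\poly(1/\delta,\log(NM))$ bits, plus the space needed to evaluate $\psi$.
\end{lemma}
\begin{proof}
Pad $N$ to a power of two, and let $k=\lceil16/\delta^4\rceil$. For each rate $\theta\in\{1,\frac12,\dots,\frac1N\}$, keep each coordinate with probability $\theta$, pairwise independently, and store $\mu_k$ of the kept part of $y$. Let $E_\theta=\theta^{-1}\sum_{i\text{ kept}}\psi(i,y_i)$. Output $E_\theta$ for the largest $\theta$ at which at most $k$ non-zero coordinates are kept. This can be computed by Lemma~\ref{lem:recovery}.

Let $\nu=\|y\|_0$. If $\nu\le k$, the output is exact. Otherwise, some rate $\theta^*$ has $\delta k/4<\theta^*\nu\le\delta k/2$. By Markov's inequality, the rate used is at least $\theta^*$, except with probability $\delta/2$. Each $E_\theta$ is unbiased and has variance at most $\nu/\theta$. By Chebyshev's inequality, the probability that some $E_\theta$ with $\theta\ge\theta^*$ errs by more than $\delta\nu$ is at most
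\[ \sum_{\theta\ge\theta^*}\frac1{\delta^2\theta\nu}\le\frac8{\delta^3k}\le\frac\delta2. \qedhere \]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sketch}}

Let $v(\rho)=|\Z^m\cap\cB(0,\rho)|$. The unit cubes centered at these lattice points lie inside $\cB(0,\rho+\sqrt m/2)$ and cover $\cB(0,\rho-\sqrt m/2)$. Comparing volumes, for $\rho\ge0$ and $R>\sqrt m/2$ we get
\begin{equation}\label{eq:volume}
\frac{v(\rho)}{v(R)}\le\left(\frac{\rho+\sqrt m/2}{R-\sqrt m/2}\right)^m.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
Say that a component $A$ has \emph{type} $j$ if $(j-1)t<\diam(A)+t\le jt$. A sparse component has at most $K$ points, so its type is at most $K$. We treat each type $j\in\{1,\dots,K\}$ separately and add up the results. Fix $j$, let $c_{t,j}$ and $g_{t,j}$ count the components and the sparse components of type $j$, and set
\[ r=jt,\qquad R=r/\eps. \]

\smallskip\noindent\textbf{Leaders.}
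A \emph{leader} of $G_t$, or of an induced subgraph, is the lexicographically first point of one of its components of type $j$. Being a leader is a local property: for $p\in V_t$,
\begin{equation}\label{eq:local}
\text{if }V_t\cap\cB(p,r)\subseteq U\subseteq V_t,\text{ then $p$ is a leader of $G_t(U)$ iff it is a leader of $G_t$.}
\end{equation}
Indeed, suppose that the component of $p$ in either graph has type $j$. Then this component and all its neighbors in $G_t$ lie in $\cB(p,r)$, so it is a component of both graphs.

\smallskip\noindent\textbf{Windows.}
The \emph{window} of $z\in\Z^m$ is $U_z=V_t\cap\cB(z,R+r)$. If $|U_z|\le K$, let $\phi(z)$ be the number of leaders of $G_t(U_z)$ that lie in $\cB(z,R)$. Otherwise, let $\phi(z)=0$. We claim that
\begin{equation}\label{eq:sandwich}
X=\frac1{v(R)}\sum_{z\in\Z^m}\phi(z)\qquad\text{satisfies}\qquad g_{t,j}\le X\le c_{t,j}.
\end{equation}
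A point $p\in V_t$ can be counted only by the $v(R)$ centers $z\in\cB(p,R)$, and for each of these (\ref{eq:local}) applies to $U_z$. So only leaders of $G_t$ are counted, and each contributes at most $1$ to $X$. Now let $p$ lead a sparse component $A$. Each of these windows lies in $\cB(p,3R)$, and $3R\le C(\diam(A)+t)$ because $r\le2(\diam(A)+t)$. So each has at most $K$ points, and $p$ contributes exactly $1$. This proves (\ref{eq:sandwich}).

Since $\sqrt m\le r=\eps R$, inequality (\ref{eq:volume}) bounds the number of non-empty windows by
\begin{equation}\label{eq:nonempty}
|V_t|\,v(R+r)\le\left(\frac{1+3\eps/2}{1-\eps/2}\right)^m|V_t|\,v(R)\le\Gamma\,|V_t|\,v(R),\qquad\text{where }\Gamma=e^{4\eps m}.
\end{equation}

\smallskip\noindent\textbf{The sketch.}
The points of $V_t$ and the centers of non-empty windows lie in a known box with $2^{\polylog}$ lattice points. We index vectors by this box. Let $x^t_a=|\{p\in P:f_t(p)=a\}|$, so that $x^t$ is linear in $x$ and has support $V_t$. Define
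\[ y_z=\mu_K\big(\text{the restriction of $x^t$ to }\cB(z,R+r)\big). \]
Then $y$ is a non-negative integer vector, linear in $x$, with $\|y\|_1\le2^{\polylog}$. We have $y_z\ne0$ exactly when $U_z$ is non-empty. By Lemma~\ref{lem:recovery}, $\phi(z)$ can be computed from $(z,y_z)$ in $\polylog$ space.

Apply Lemma~\ref{lem:sums} to $y$, with $\psi(z,y_z)=\phi(z)/K$ and $\delta=\eta/(8K^2\Gamma)$. By (\ref{eq:nonempty}), this estimates $X$ to additive error
\[ K\delta\|y\|_0/v(R)\le\eta|V_t|/(8K). \]
Let $Y_t$ be the sum of these estimates over the $K$ types. By (\ref{eq:sandwich}), it lies within $\eta|V_t|/8$ of $[g_t,c_t]$, except with probability $K\delta\le1/(10L)$.

The vector $y$ is never stored. On an update we enumerate the affected centers $z$ one at a time, and pass the change in each $y_z$ to the sketch. The number $v(R)$ is also computed by enumeration. The total space is $\poly(1/\delta)\polylog=\Gamma^{O(1)}\polylog$.
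\end{proof}

\section{Improving the Exponent}\label{sec:sharp}

A window of radius $R+r$ contains all of $\cB(p,r)$ whenever $p\in\cB(z,R)$. However, we only need it to contain at most $K+1$ particular points of that ball, and only for most $z$. A thinner margin is enough for this. The same effect underlies the Euclidean hashing schemes of~\cite{AI06,ALRW17}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\gamma=2\eps^2+\frac4m\lceil\ln(16K^2/\eta)\rceil$, so that $e^{\gamma m}=n^{O(\eps^2)}\polylog$. It suffices to prove Lemma~\ref{lem:sketch} with space $e^{O(\gamma m)}\polylog$. If $\gamma\ge\eps$, we have already done so. Otherwise, repeat its proof with the smaller windows $U_z=V_t\cap\cB(z,(1+\gamma)R)$.

Since $\gamma\ge\eps^2+1/m\ge2\eps/\sqrt m$ and $R\ge4m/\eps$, we have $\sqrt m/2\le\gamma R/16$. So (\ref{eq:volume}) gives
\[ \frac{v((1+\gamma)R)}{v(R)}\le e^{2\gamma m},\qquad \frac{v((1-\gamma/2)R)}{v(R)}\le e^{-\gamma m/4}\le\frac{\eta}{16K^2}. \]
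The first bound lets us take $\Gamma=e^{2\gamma m}$. It remains to replace (\ref{eq:sandwich}).

Let $p,q\in V_t$ with $\|p-q\|\le r=\eps R$, and suppose that $z\in\cB(p,R)$ has $q\notin U_z$. By the parallelogram law,
\[ \|z-(2p-q)\|^2=2\|z-p\|^2+2\|p-q\|^2-\|z-q\|^2\le(1+2\eps^2-2\gamma)R^2\le(1-\gamma/2)^2R^2. \]
As $2p-q$ is a lattice point, this happens for at most an $\eta/(16K^2)$ fraction of the centers in $\cB(p,R)$.

Let $T_p$ be $V_t\cap\cB(p,r)$ if this set has at most $K$ points, and any $K+1$ of its points otherwise. By a union bound, $T_p\subseteq U_z$ for all but an $\eta/(8K)$ fraction of the centers $z\in\cB(p,R)$. For such a center, either $|U_z|>K$ or (\ref{eq:local}) applies to $U_z$. So a point that is not a leader of $G_t$ contributes at most $\eta/(8K)$ to $X$. A leader contributes at most $1$, and the leader of a sparse component contributes at least $1-\eta/(8K)$. Hence $X$ lies within $\eta|V_t|/(8K)$ of $[g_{t,j},c_{t,j}]$. Adding the sampling error and summing over the $K$ types gives a total error of at most $\eta|V_t|/4$, as required.
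\end{proof}

\begin{thebibliography}{CFJKVY22}

\bibitem[AI06]{AI06}
A.~Andoni and P.~Indyk. Near-optimal hashing algorithms for approximate nearest neighbor in high dimensions. In \emph{FOCS}, 2006.

\bibitem[AIK08]{AIK08}
A.~Andoni, P.~Indyk, and R.~Krauthgamer. Earth mover distance over high-dimensional spaces. In \emph{SODA}, 2008.

\bibitem[ALRW17]{ALRW17}
A.~Andoni, T.~Laarhoven, I.~Razenshteyn, and E.~Waingarten. Optimal hashing-based time-space trade-offs for approximate near neighbors. In \emph{SODA}, 2017.

\bibitem[Bor26]{Bor26}
O.~Bor\r{u}vka. O jist\'em probl\'emu minim\'aln\'im. \emph{Pr\'ace Moravsk\'e P\v{r}\'irodov\v{e}deck\'e Spole\v{c}nosti}, 3, 1926.

\bibitem[CCJLW23]{CCJLW23}
X.~Chen, V.~Cohen-Addad, R.~Jayaram, A.~Levi, and E.~Waingarten. Streaming Euclidean MST to a constant factor. In \emph{STOC}, 2023. arXiv:2212.06546.

\bibitem[CFJKVY22]{CFJKVY22}
A.~Czumaj, A.~Filtser, S.~H.-C.~Jiang, R.~Krauthgamer, P.~Vesel\'y, and M.~Yang. Streaming facility location in high dimension via geometric hashing. arXiv:2204.02095, 2022.

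\bibitem[CJLW22]{CJLW22}
X.~Chen, R.~Jayaram, A.~Levi, and E.~Waingarten. New streaming algorithms for high dimensional EMD and MST. In \emph{STOC}, 2022.

\bibitem[CRT05]{CRT05}
B.~Chazelle, R.~Rubinfeld, and L.~Trevisan. Approximating the minimum spanning tree weight in sublinear time. \emph{SIAM J. Comput.}, 34(6), 2005.

\bibitem[CS09]{CS09}
A.~Czumaj and C.~Sohler. Estimating the weight of metric minimum spanning trees in sublinear time. \emph{SIAM J. Comput.}, 39(3), 2009.

\bibitem[CW09]{CW09}
K.~L.~Clarkson and D.~P.~Woodruff. Numerical linear algebra in the streaming model. In \emph{STOC}, 2009.

\bibitem[FIS05]{FIS05}
G.~Frahling, P.~Indyk, and C.~Sohler. Sampling in dynamic data streams and applications. In \emph{SoCG}, 2005.

\bibitem[GT01]{GT01}
P.~B.~Gibbons and S.~Tirthapura. Estimating simple functions on the union of data streams. In \emph{SPAA}, 2001.

\bibitem[Ind04]{Ind04}
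P.~Indyk. Algorithms for dynamic geometric problems over data streams. In \emph{STOC}, 2004.

\bibitem[Jer99]{Jer99}
R.~L.~Jerrard. Lower bounds for generalized Ginzburg--Landau functionals. \emph{SIAM J. Math. Anal.}, 30(4), 1999.

\bibitem[OS26]{OS26}
E.~Oh and H.~Shin. Constant-round massively parallel algorithms for approximate MSTs in metric spaces. arXiv:2611.06092, 2026.

\bibitem[PSW26]{PSW26}
A.~Padaki, K.~Singal, and E.~Waingarten. A near-optimal space lower bound for Euclidean diameter estimation in dynamic streams. arXiv:2609.19089, 2026.

\bibitem[San98]{San98}
E.~Sandier. Lower bounds for the energy of unit vector fields and applications. \emph{J. Funct. Anal.}, 152(2), 1998.

\end{thebibliography}
\end{document}
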